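\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\No}{N_{\mathrm{odd}}}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\title[Critical zeros in very short intervals]{Critical zeros of the Riemann zeta function in very short intervals}
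\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Karatsuba proved that a positive proportion of the zeros of the Riemann zeta function with ordinates in $(T,T+T^\theta]$ lie on the critical line when $\theta>27/82$. We count critical zeros in shorter intervals. For $1/6<\theta\le3/10$ and every large $T$, we show unconditionally that there are at least $T^{(19\theta-3)/9-\varepsilon}$ critical zeros of odd order in this range. We also count the sign changes of the $k$th derivative of Hardy's function for $k\ge1$ and $\theta>3/(20k+19)$. Both results come from a localized mean value theorem. To prove it, we regard short pieces of the zeta sum as values of a theta function along one orbit in a quotient of the Jacobi group, and apply decoupling for the moment curve on that quotient.
\end{abstract}
\maketitle

\section{Introduction}

The Riemann hypothesis places every non-trivial zero of $\zeta(s)$ on the line $\Re(s)=1/2$. Hardy \cite{Hardy} found infinitely many zeros there, and Selberg \cite{Selberg} a positive proportion. Levinson \cite{Levinson} and Conrey \cite{Conrey} obtained the proportions $1/3$ and $2/5$. In 2026, an argument found by Claude and verified by Alp\"oge and Furman \cite{AF} showed that more than $67.25\%$ of the zeros are simple and critical. Lamzouri \cite{Lamzouri} found a second proof, and Knausg\aa rd \cite{Knausgard} reached $67.35\%$.

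One would like to know that critical zeros are plentiful near every height. Let $\No(T,H)$ be the number of distinct zeros $1/2+i\gamma$ of odd order with $T<\gamma\le T+H$. Their ordinates are the sign changes of Hardy's function
\[
 Z(t)=e^{i\vartheta(t)}\zeta(\tfrac12+it),\qquad
 \vartheta(t)=\arg\Gamma\Big(\frac14+\frac{it}2\Big)-\frac t2\log\pi .
\]
It is expected that
\begin{equation}\label{eq:expected}
 \No(T,T^\theta)\gg T^\theta\log T
\end{equation}
for each fixed $\theta>0$. Selberg \cite{Selberg} proved this for $\theta>1/2$, and Karatsuba \cite{Karatsuba84} for $\theta>27/82=0.3292\ldots$. For simple critical zeros the same lower bound is due to Steuding \cite{Steuding} when $\theta\ge0.552$. Wang \cite{Wang} recently used Lamzouri's method to give explicit proportions for $\theta>0.5501\ldots$.

In shorter intervals the classical results produce a single zero. Hardy and Littlewood \cite{HL} showed that $\No(T,T^\theta)\ge1$ for $\theta>1/4$. The exponent was lowered to $1/6$ by Moser \cite{Moser} and Balasubramanian \cite{Bala}, to $5/32$ by Karatsuba \cite{Karatsuba81}, and to $0.1559\ldots$ by Ivi\'c \cite[Chapter~10]{Ivic}. Subdividing an interval then gives
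\begin{equation}\label{eq:old}
 \No(T,T^\theta)\gg T^{\theta-0.156}\qquad(\theta\ge0.156).
\end{equation}
Our first theorem improves \eqref{eq:old} by a power of $T$.

\begin{theorem}\label{thm:main}
Fix $1/6<\theta\le3/10$ and $\eps>0$. For all sufficiently large $T$,
\[
 \No(T,T^\theta)\ge T^{(19\theta-3)/9-\eps}.
\]
\end{theorem}

At $\theta=1/4$, for instance, the exponent is $7/36=0.194\ldots$, against $0.094$ in \eqref{eq:old}. It rises to the expected exponent $\theta$ at the upper end of the range. The theorem falls short of the natural goal in two ways: it does not give the positive proportion \eqref{eq:expected}, and it does not show that the zeros are simple.

For derivatives of $Z$ the intervals can be much shorter. Karatsuba \cite{Karatsuba81} proved that $Z^{(k)}$ changes sign in $(T,T+T^\theta]$ when $\theta>1/(6k+6)$. Our second theorem lowers this exponent and counts the sign changes.

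\begin{theorem}\label{thm:derivatives}
Fix an integer $k\ge1$, a number $3/(20k+19)<\theta\le3/10$, and $\eps>0$. For all sufficiently large $T$, the function $Z^{(k)}$ has at least
\[
 T^{\theta-\frac{3-10\theta}{20k+9}-\eps}
\]
sign changes in $(T,T+T^\theta]$.
\end{theorem}

For $k=1$ this gives a local extremum of $Z$ in every interval $(T,T+T^{1/13+\eps}]$, where Karatsuba's exponent is $1/12$.

The function $Z$ can keep its sign for a long time only if the terms of the zeta sum with $n$ close to $\sqrt{T/2\pi}$ are unusually large. Theorem~\ref{thm:mean} bounds their mean square. If van der Corput's second derivative test is used in its place, our argument gives the exponent $2\theta-1/3$ in Theorem~\ref{thm:main}, which reaches $\theta$ only at $\theta=1/3$.

The proof of Theorem~\ref{thm:mean} draws on several earlier ideas. The comparison of short arcs modulo $\SL_2(\Z)$ is the basis of the Bombieri--Iwaniec method \cite{BI}, into which Bourgain \cite{Bourgain} introduced decoupling. We use theta sums as functions on the Jacobi group, as in Marklof \cite{Marklof}, and our flow is a perturbation of that of Elkies and McMullen \cite{EM}. Decoupling has been applied to unipotent flows, through projection theorems, by Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY}. Our weights imitate the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, and the final induction is a form of the high--low argument of Guth, Solomon and Wang \cite{GSW}. The exponent $3/10$ is the counterpart of Swinnerton-Dyer's exponent $3/5$ for lattice points on a curve \cite{SD}.

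Section~\ref{sec:theta} states the mean value theorem and expresses it through theta functions. Section~\ref{sec:decoupling} proves a weighted decoupling inequality and two consequences of it, and Section~\ref{sec:mean} deduces the mean value theorem. The results on zeros follow in Sections~\ref{sec:main} and~\ref{sec:derivatives}.

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$ and
\[
 L=\log T,\qquad P=\sqrt{T/2\pi},\qquad \kappa=P^{1/3},\qquad Q=\kappa^2\asymp T^{1/3}.
\]
We fix a smooth $\phi\ge0$, supported in $[-1,1]$, with $\sum_{j\in\Z}\phi(y-j)=1$; then $\int\phi=1$. The symbol $\avg$ denotes a mean value. Implied constants may depend on all fixed parameters and test functions, but never on $T$.

\section{Short sums as theta functions}\label{sec:theta}

Our main analytic result is the following.

\begin{theorem}\label{thm:mean}
Fix $0<\lambda\le4/27$, $\eps>0$ and a real smooth function $w$ supported in $[-1,1]$. Put $U=T^\lambda$. Then
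\begin{equation}\label{eq:mean}
 \int_T^{T+2T^{3/10}}\Big|\sum_n n^{-1/2-it}\,w\Big(U\log\frac nP\Big)\Big|^2dt
 \ll T^{3/10+\eps}U^{-9/10}.
\end{equation}
\end{theorem}

Until the end of Section~\ref{sec:mean} we fix $0<\delta<\lambda/100$ and put
\[
 \ell=Q/U,\qquad R=\lfloor T^\delta\rfloor,\qquad
 M=\lfloor T^{\delta^2}\rfloor,\qquad r=4\lceil\delta^{-2}\rceil .
\]
For large $T$ we have
\begin{equation}\label{eq:sizes}
 M^{91}\le R,\qquad Q^{5/9}\ll\ell\le QM^{-5}.
\end{equation}

\subsection*{The Jacobi group}
We recall some standard facts from \cite[Chapter~4]{Folland}. Let $q(u,v)$ be a real polynomial of degree at most two. Interpret $u$ as multiplication by the variable of $L^2(\R)$, interpret $v$ as $(2\pi i)^{-1}d/du$, and interpret $uv$ as $(uv+vu)/2$. Let $X_q$ be $2\pi i$ times the resulting operator. Then
\[
 [X_q,X_{q'}]=X_{\{q,q'\}},\qquad \{q,q'\}=\partial_vq\,\partial_uq'-\partial_uq\,\partial_vq'.
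\]
The unitary operators $\exp X_q$ generate a six-dimensional unimodular Lie group $\cG$, which acts smoothly on the Schwartz space $\mathcal S(\R)$. Its centre is the circle of scalars, generated by $X_1$, and the quotient by the centre is $\SL_2(\R)\ltimes\R^2$. The image $\bar g$ of $g\in\cG$ is the affine map of the $(u,v)$-plane for which
\begin{equation}\label{eq:conj}
 g^{-1}X_qg=X_{q\circ\bar g}.
\end{equation}
We write $\lin(g)$ for its linear part.

Let $\Gamma\subset\cG$ be generated by translation by $1$, multiplication by $e(u(u+1)/2)$, and the Fourier transform. All three preserve $f\mapsto\sum_{n\in\Z}f(n)$, so $\Gamma$ contains no scalar other than $1$. Its image lies in $\SL_2(\Z)\ltimes(\frac12\Z)^2$, contains $\Z^2$, and maps onto $\SL_2(\Z)$. Hence $\cX=\Gamma\backslash\cG$ carries a finite right-invariant measure $dg$. We let $X_q$ act on functions on $\cX$ by $X_qF(g)=\frac d{dt}F(g\exp tX_q)|_{t=0}$. For $f\in\mathcal S(\R)$, the theta function
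\[
 \Theta_f(g)=\sum_{n\in\Z}(gf)(n)
\]
is smooth on $\cX$, and $X_q\Theta_f=\Theta_{X_qf}$.

Let $\omega_0(g)$ be the reciprocal of the length of a shortest nonzero vector of $\lin(g)^{-1}\Z^2$. It changes by a bounded factor under bounded right translations. Convolving it on the right with a fixed bump function, we get a smooth function $\omega\asymp\omega_0$ on $\cX$, invariant under the centre, each of whose derivatives is $O(\omega)$. We have $\omega\gg1$. Also $\int_\cX\omega<\infty$, since the set where $\omega_0>y$ has measure $O(y^{-2})$.

\begin{lemma}\label{lem:theta}
For $f$ in a bounded subset of $\mathcal S(\R)$, we have $|\Theta_f|^2\ll\omega$.
\end{lemma}

\begin{proof}
After multiplying $g$ on the left by an element of $\Gamma$, we may assume that $\lin(g)^{-1}(0,1)$ is a shortest vector. Its length $\rho$ is at most $2$. By the Iwasawa decomposition,
\[
 |(gf)(u)|=\rho^{-1/2}|f_1((u-a)/\rho)|,
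\]
where $a\in\R$ and $f_1$ is the image of $f$ under an element of a fixed compact subgroup. Since $f_1$ lies in a bounded subset of $\mathcal S(\R)$, summing over $u\in\Z$ gives $\Theta_f(g)\ll\rho^{-1/2}$.
\end{proof}

\subsection*{The orbit}
Define $g_0,d_s,a_s\in\cG$, for $s\in\R$, by
\begin{align*}
 (g_0f)(x)&=P^{iT}\kappa^{-1/2}e\big(P(x-P)-\tfrac12(x-P)^2\big)f\big((x-P)/\kappa\big),\\
 (d_sf)(x)&=e^{(-1/2+iT)s/Q}f(e^{-s/Q}x),\qquad a_s=g_0^{-1}d_sg_0 .
\end{align*}
Then $\bar g_0(u,v)=(P+\kappa u,\,P-\kappa u+v/\kappa)$ and $\bar d_s=\diag(e^{s/Q},e^{-s/Q})$. Therefore
\begin{equation}\label{eq:flow}
 \begin{aligned}
 u\circ\bar a_s&=Q(e^{s/Q}-1)+e^{s/Q}u,\\
 v\circ\bar a_s&=2Q^2(\cosh(s/Q)-1)+2Q\sinh(s/Q)\,u+e^{-s/Q}v .
 \end{aligned}
\end{equation}
Modulo the centre, the generator of $a_s$ is $X_{q_0}$ with $q_0=u^2-v-uv/Q$.

Give $u$ the weight $1$ and $v$ the weight $2$. Let $m$ run over the monomials $1,u,u^2,v,uv,v^2$, and write $|m|$ for the weight of $m$. Put $m_1=u$, $m_2=u^2$, $m_3=uv$ and $m_4=v^2$. For $|s|\le Q$, \eqref{eq:flow} gives
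\begin{equation}\label{eq:triangular}
 m\circ\bar a_s=\sum_{|m'|\le|m|}c_{m,m'}(s)\,m',\qquad c_{m,m'}(s)\ll|s|^{|m|-|m'|},
\end{equation}
and
\begin{equation}\label{eq:leading}
 c_{m_j,1}(s)=s^j\big(1+O(|s|/Q)\big),\qquad
 c_{m_j,u}(s)=js^{j-1}\big(1+O(|s|/Q)\big).
\end{equation}
For $\Delta\ge1$ put $Y^\Delta_m=\Delta^{-|m|}X_m$. The bracket $\{m,m'\}$ is homogeneous of weight $|m|+|m'|-3$. Thus $[Y^\Delta_m,Y^\Delta_{m'}]$ has coefficients $O(\Delta^{-3})$ in the basis $(Y^\Delta_m)$.

Let
\[
 \psi(u)=(1+u/Q)^{-1/2}e(\varphi(u)),\qquad
 \varphi(u)=Q^3\log(1+u/Q)-Q^2u+\tfrac12Qu^2 .
\]
Then $\varphi'(u)=u^2/(1+u/Q)$. The formula defining $g_0$ sends $\psi$ to $\kappa x^{-1/2+iT}$, a function fixed by $d_s$. For $1\le\Delta\le\ell$ and $W\in C_c^\infty(\R)$, put
\[
 \psi_{\Delta,W}(u)=\Delta^{-1/2}\psi(u)\,W\Big(\frac{Q\log(1+u/Q)}\Delta\Big),\qquad
 A_{\Delta,W}=\Theta_{\psi_{\Delta,W}},
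\]
with $\psi_{\Delta,W}(u)=0$ for $u\le-Q$. Writing $s_n=Q\log(n/P)$, we obtain
\begin{align}
 A_{\Delta,W}(ga_s)&=A_{\Delta,W(\cdot-s/\Delta)}(g),\label{eq:shift}\\
 A_{\Delta,W}(g_0a_s)&=\kappa\Delta^{-1/2}\sum_n n^{-1/2+iT}\,W\Big(\frac{s_n-s}\Delta\Big).\label{eq:sum}
\end{align}

A \emph{block of length $\Delta$} is a function $A_{\Delta,W}$ with $W$ supported in $[-1,1]$ and each derivative of $W$ bounded independently of $T$. The constants in estimates for blocks may depend on these bounds.

If $A$ is a block of length $\Delta$, then so is $Y^\Delta_mA$. Indeed, put $y=Q\log(1+u/Q)/\Delta$. The operator $u/\Delta$ multiplies $W(y)$ by $u/\Delta$, and $v/\Delta^2$ acts on $W$ as
\[
 \frac1{\Delta^2}\Big(\varphi'(u)-\frac1{4\pi i(Q+u)}\Big)+\frac1{2\pi i\Delta^3(1+u/Q)}\frac d{dy}.
\]
These coefficients and all their $y$-derivatives are bounded on $[-1,1]$.

We measure the height of an arc in the cusp by
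\[
 \sigma_\Delta(g)=\frac1\Delta\int_{|s|\le2\Delta}\omega(ga_s)\,ds .
\]

\begin{lemma}\label{lem:cusp}
Fix $C>0$ and let $1\le\Delta\le\ell^{1/10}$. Then
\[
 \int_{|s|\le C\ell}\omega(g_0a_s)\,ds\ll L\ell,\qquad
 \int_{\substack{|s|\le C\ell\\ \sigma_\Delta(g_0a_s)>M}}\sigma_\Delta(g_0a_s)\,ds\ll\frac{L\ell}\Delta .
\]
\end{lemma}

\begin{proof}
Let $|s|\ll\ell$. Since $g_0a_s=d_sg_0$, the lattice $\lin(g_0a_s)^{-1}\Z^2$ consists of the vectors
\[
 \big(ae^{-s/Q}/\kappa,\ \kappa(ae^{-s/Q}-be^{s/Q})\big),\qquad a,b\in\Z .
\]
A shortest vector has length at most $2$, so we may take $(a,b)=1$ and $1\le a\le3\kappa$. Hence $\omega(g_0a_s)\ll\sum_{b/a}\omega_{b/a}(s)$, summed over these fractions, where
\[
 \omega_{b/a}(s)=\frac1{a/\kappa+\kappa a|e^{-2s/Q}-b/a|}
 \quad\text{if }\ |e^{-2s/Q}-b/a|\le\frac3{\kappa a},
\]
and $\omega_{b/a}(s)=0$ otherwise. The integral of one term over $|s|\ll\ell$ is $O(\kappa L/a)$.

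Reduced fractions with $B\le a<2B$ are $\gg B^{-2}$ apart. Thus only $O(1+B^2|J|/Q)$ of them contribute on an interval $J$, and their contribution to the integral over $J$ is
\begin{equation}\label{eq:farey}
 \ll L\big(\kappa/B+B|J|/\kappa\big).
\end{equation}
By \eqref{eq:sizes} we have $\kappa\ll\ell^{9/10}\le\ell/\Delta$. Summing \eqref{eq:farey} over dyadic $B\le3\kappa$ proves the first bound.

By \eqref{eq:farey} with $|J|=4\Delta$, the ranges $B>\kappa/\Delta$ contribute $O(L)$ to $\sigma_\Delta(g_0a_s)$. Wherever $\sigma_\Delta(g_0a_s)>M$, it is therefore bounded by a constant times the contribution of the ranges $B\le\kappa/\Delta$. The integral of that contribution is $\ll L(\kappa+\ell/\Delta)\ll L\ell/\Delta$.
\end{proof}

\section{A weighted decoupling inequality}\label{sec:decoupling}

We quote the theorem of Bourgain, Demeter and Guth. Write $\gamma(t)=(t,\dots,t^d)$.

\begin{proposition}[{\cite[Theorem~1.2]{BDG}}]\label{prop:BDG}
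Let $d\ge2$, $p=d(d+1)$ and $\cC=[0,M^d]^d$. For an integrable function $G$ on $[0,1]$ put $E_JG(\alpha)=\int_JG(t)e(\alpha\cdot\gamma(t))\,dt$. There is a probability measure $\mu$ on $\R^d$, independent of $G$, such that for every $\eta>0$,
\[
 \avg_{\alpha\in\cC}|E_{[0,1]}G(\alpha)|^p\ll_{d,\eta}M^\eta
 \Big(\sum_J\|E_JG\|_{L^p(\mu)}^2\Big)^{p/2},
\]
where $J$ runs over the partition of $[0,1]$ into $M$ equal intervals.
\end{proposition}

Here $\mu$ is the normalized weight of \cite{BDG} for a ball of radius $\asymp M^d$ containing $\cC$.

We transfer this inequality to $\cX$. Let $D\ge1$ and $Y_m=Y^D_m$. Let $(f_s)$ be a smooth family of functions on $\cX$, and let $\nu$ be a positive continuous function on $\cX$ that is invariant under the centre. We consider two cases.
\begin{enumerate}
\item[(I)] Here $d=4$ and $X_1f_s=2\pi if_s$. We assume that $\nu(g\exp\sum t_mY_m)\asymp\nu(g)$ whenever all $t_m\ll1$. The \emph{letters} are the operators $Y_m$.
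\item[(II)] Here $d=3$, $D\ge M^4$ and $X_1f_s=0$. We assume that $\nu(g\exp\sum t_mY_m)\asymp\nu(g)$ whenever $t_u\ll M^3$ and all other $t_m\ll1$. The \emph{letters} are the operators $Y_m$ and $M^3(Y_u-2\pi i)$.
\end{enumerate}
In both cases $p=d(d+1)$, and $f^{[n]}$ denotes the pointwise maximum of $|\mathsf Df|$ over all products $\mathsf D$ of at most $n$ letters. For an interval $I$ put $\cN_I(g)=\int_I\nu(ga_s)\,ds$.

\begin{proposition}\label{prop:weighted}
In either case, if $|I|\le QM^{-4}$, then
\begin{equation}\label{eq:weighted}
 \int_\cX\Big|\int_If_s(ga_s)\,ds\Big|^p\cN_I(g)^{1-p/2}\,dg
 \ll M^{41}D^{p/2}\int_I\int_\cX\big(f_s^{[r]}\big)^p\nu^{1-p/2}\,dg\,ds .
\end{equation}
\end{proposition}

\begin{proof}
We show by induction on $n$ that, if also $|I|\le DM^{4+n}$, then \eqref{eq:weighted} holds with $M^{40+n\delta^2}$ in place of $M^{41}$ and $4n$ in place of $r$. The proposition is the case $n=\lfloor\delta^{-2}\rfloor$.

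The inequalities of Cauchy and H\"older give
\[
 \Big|\int_If_s(ga_s)\,ds\Big|^p\le|I|^{p/2}\cN_I(g)^{p/2-1}\int_I\big(|f_s|^p\nu^{1-p/2}\big)(ga_s)\,ds .
\]
Since $p\le20$ and $dg$ is invariant, this settles all intervals with $|I|\le DM^4$.

For the induction step let $|I|>DM^4$. By invariance we may assume that $I=[0,|I|]$. Write $t=s/|I|$. For $1\le j\le d$ put
\[
 q_j=\frac{m_j}{|I|^j}\quad\text{in case (I)},\qquad
 q_j=\frac{m_{j+1}}{(j+1)D|I|^j}\quad\text{in case (II)}.
\]
For $\alpha\in\cC$ let $h_\alpha=\exp\sum_j\alpha_jX_{q_j}$. By \eqref{eq:conj},
\[
 h_\alpha a_s=a_s\exp\Xi,\qquad \Xi=\sum_j\alpha_j\Xi_j,\qquad \Xi_j=X_{q_j\circ\bar a_s}.
\]
Put $Y_*=X_1$ in case (I). In case (II) put $Y_*=Y_u$ and work modulo the centre, which acts trivially. Both $|I|/Q$ and $D/|I|$ are at most $M^{-4}$, so \eqref{eq:triangular} and \eqref{eq:leading} give
\begin{equation}\label{eq:Xi}
 \Xi_j=t^jY_*+\sum_mO(M^{-4})Y_m .
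\end{equation}
The hypothesis on $\nu$ now shows that
\begin{equation}\label{eq:constant}
 \cN_J(gh_\alpha)\asymp\cN_J(g)\qquad(\alpha\in\cC,\ J\subset I).
\end{equation}

We claim that
\[
 \Phi_s(g,\alpha)=e(-\alpha\cdot\gamma(t))\,f_s(gh_\alpha a_s)
\]
varies slowly on $\cC$. Differentiating a function of $ga_s\exp\Xi$ with respect to $\alpha_j$ amounts to applying the vector field
\[
 \widetilde\Xi_j=\sum_{b\ge0}\frac{(-\ad\Xi)^b}{(b+1)!}\,\Xi_j .
\]
In case (I), each $M^4\ad\Xi_j$ has norm $O(1)$ in the basis $(Y_m)$ and annihilates $Y_*$. In case (II), each $M^3\ad\Xi_j$ has norm $O(M^3D^{-3})=O(M^{-4})$. In both cases, therefore,
\[
 \widetilde\Xi_j=t^jY_*+M^{-4}\sum_mb_{j,m}(s,\alpha)Y_m,
\]
where the $b_{j,m}$ and all their derivatives in the variable $\alpha/M^d$ are bounded on $\cC$. The operator $M^d(Y_*-2\pi i)$ annihilates $f_s$ and its derivatives in case (I), and is a letter in case (II). It follows that, for $\mathbf j\in\{0,1\}^d$,
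\begin{equation}\label{eq:slow}
 \Phi^{\mathbf j}_s(g,\alpha):=(M^d\partial_\alpha)^{\mathbf j}\Phi_s(g,\alpha)
 =e(-\alpha\cdot\gamma(t))\,(\mathsf D_{\mathbf j,s,\alpha}f_s)(gh_\alpha a_s).
\end{equation}
Here $\mathsf D_{\mathbf j,s,\alpha}$ is a linear combination of products of at most four letters, with bounded coefficients that do not depend on $g$.

The fundamental theorem of calculus in each variable gives
\begin{equation}\label{eq:sobolev}
 \sup_\cC|G|^p\ll\sum_{\mathbf j\in\{0,1\}^d}\avg_{\beta\in\cC}\big|(M^d\partial_\beta)^{\mathbf j}G(\beta)\big|^p
\end{equation}
for smooth $G$. On the left of \eqref{eq:weighted}, replace $g$ by $gh_\alpha$ and average over $\alpha\in\cC$. Use \eqref{eq:constant}, and apply \eqref{eq:sobolev} to $G(\beta)=\int_Ie(\alpha\cdot\gamma(t))\Phi_s(g,\beta)\,ds$ at the point $\beta=\alpha$. The left side of \eqref{eq:weighted} is then
\begin{equation}\label{eq:separated}
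 \ll\sum_{\mathbf j}\avg_{\beta\in\cC}\int_\cX\cN_I(g)^{1-p/2}
 \avg_{\alpha\in\cC}\Big|\int_Ie(\alpha\cdot\gamma(t))\Phi^{\mathbf j}_s(g,\beta)\,ds\Big|^pdg .
\end{equation}

Split $I$ into $M$ equal intervals $J$. Let $B_J$ be the $L^p(\mu)$ norm, in $\alpha$, of the innermost integral restricted to $J$. By Proposition~\ref{prop:BDG} and H\"older's inequality, the mean over $\alpha$ is
\[
 \ll M^{\delta^2}\Big(\sum_JB_J^2\Big)^{p/2}
 \le M^{\delta^2}\cN_I(g)^{p/2-1}\sum_JB_J^p\,\cN_J(g)^{1-p/2},
\]
because $\sum_J\cN_J=\cN_I$. Insert this in \eqref{eq:separated}. Use \eqref{eq:constant} to replace $\cN_J(g)$ by $\cN_J(gh_\beta)$, and take $gh_\beta$ as the new variable. By \eqref{eq:slow} the result is
\[
 \ll M^{\delta^2}\sum_{\mathbf j}\avg_{\beta\in\cC}\int\sum_J\int_\cX
 \Big|\int_J\tilde f_s(ga_s)\,ds\Big|^p\cN_J(g)^{1-p/2}\,dg\,d\mu(\alpha),
\]
where $\tilde f_s=e((\alpha-\beta)\cdot\gamma(t))\,\mathsf D_{\mathbf j,s,\beta}f_s$. This family belongs to the same case as $(f_s)$, and $\tilde f_s^{[4n-4]}\ll f_s^{[4n]}$ uniformly in $\alpha$ and $\beta$. The induction hypothesis for each $J$ completes the proof.
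\end{proof}

Case (I) bounds a high moment of a block.

\begin{lemma}\label{lem:moment}
Every block $A$ of length $\Delta$ satisfies
\[
 |A|^2\ll\Delta\sigma_\Delta,\qquad \int_\cX|A|^{20}\sigma_\Delta^{-9}\,dg\ll M^{41}.
\]
\end{lemma}

\begin{proof}
Let $A=A_{\Delta,W}$, and let $f_s$ be the block of length $1$ with weight $y\mapsto\phi(y)W((y+s)/\Delta)$. By \eqref{eq:shift},
\[
 A(g)=\Delta^{-1/2}\int_{|s|\le2\Delta}f_s(ga_s)\,ds .
\]
Take case (I) with $D=1$ and $\nu=\omega$. Lemma~\ref{lem:theta} gives $(f_s^{[r]})^2\ll\omega$, so the first bound follows from Cauchy's inequality. Proposition~\ref{prop:weighted} gives
\[
 \int_\cX\Delta^{10}|A|^{20}(\Delta\sigma_\Delta)^{-9}\,dg\ll M^{41}\Delta\int_\cX\omega\,dg,
\]
which is the second bound.
\end{proof}

Case (II) bounds the correlation of two separated blocks along our orbit. Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a block $A$ of length $\Delta$ put
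\[
 A^\circ=A\cdot\chi(\sigma_\Delta/M).
\]
Call $\cE\ge1$ \emph{admissible for $\Delta$} if, for each fixed $C$, all blocks $A$ of length $\Delta$ satisfy
\[
 \int_{|s|\le C\ell}|A(g_0a_s)|^2\,ds\ll\cE\ell .
\]

\begin{lemma}\label{lem:correlation}
Let $A_1,A_2$ be blocks of length $\Delta$, let $\cE$ be admissible for $\Delta$, and let $M^4\Delta\le D\le\ell$. Let $\Psi$ lie in a bounded subset of $C_c^\infty(\R)$. Then
\[
 \int\Psi(s/\ell)\,A_1^\circ(g_0a_{s+D})\,\overline{A_2^\circ(g_0a_s)}\,ds
 \ll\ell\,\Big(\frac{M^{91}D^{10}}\ell\Big)^{1/12}\cE^{5/12}.
\]
\end{lemma}

\begin{proof}
Put
\[
 f(g)=A_1^\circ(ga_D)\overline{A_2^\circ(g)},\qquad \cF(g)=\int\Psi(s/\ell)f(ga_s)\,ds .
\]
Both functions are invariant under the centre, and we must bound $\cF(g_0)$.

First we construct the weight. Let $\mathsf E$ denote a product of $|\mathsf E|=O(1)$ of the operators $Y^\Delta_m$. By \eqref{eq:conj} and \eqref{eq:triangular} we have $\mathsf E\sigma_\Delta\ll\sigma_\Delta$. Thus $\mathsf EA_j^\circ$ is a sum of $O(1)$ blocks of length $\Delta$, each multiplied by a bounded function supported where $\sigma_\Delta\le2M$. By Lemma~\ref{lem:moment} and admissibility,
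\begin{equation}\label{eq:three}
 |\mathsf EA_j^\circ|^2\ll\Delta M,\qquad
 \int_\cX|\mathsf EA_j^\circ|^{20}\,dg\ll M^{50},\qquad
 \int_{|s|\le C\ell}|\mathsf EA_j^\circ(g_0a_s)|^2\,ds\ll\cE\ell .
\end{equation}
Define
\[
 \nu_0=1+\sum_{j=1,2}\ \sum_{|\mathsf E|\le2r}M^{-2\max(0,|\mathsf E|-r)}|\mathsf EA_j^\circ|^2,\qquad
 \nu(g)=\nu_0(g)+\nu_0(ga_D).
\]
These functions are invariant under the centre. We have $Y^\Delta_m\nu_0\ll M\nu_0$. For the terms with $|\mathsf E|<2r$ this follows from the definition, and for those with $|\mathsf E|=2r$ from the first bound in \eqref{eq:three}.

Let $Y=\sum t_mY^D_m$, with $t_m$ as in case (II). Since $\Delta/D\le M^{-4}$, the non-central coefficients of both $Y$ and $a_D^{-1}Ya_D$ in the basis $(Y^\Delta_m)$ are $O(1/M)$. Gronwall's inequality gives $\nu(g\exp Y)\asymp\nu(g)$, as case (II) requires.

Second, we apply Proposition~\ref{prop:weighted}. By \eqref{eq:triangular}, $Y^D_m$ acts on each factor of $f$ as a bounded combination of the $Y^\Delta_{m'}$. More precisely, $Y^D_u$ acts on $A_2^\circ$ as $(\Delta/D)Y^\Delta_u$, and by \eqref{eq:flow} it acts on $A_1^\circ$ as
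\[
 2\pi i\big(1+O(D/Q)\big)+O(\Delta/D)Y^\Delta_u .
\]
The same is true if $A_1^\circ$ and $A_2^\circ$ are replaced by their derivatives. Hence every letter of case (II) sends such a product to a bounded combination of such products, with at most one more derivative. It follows that $f^{[r]}\ll\nu$. A product of $r+4$ letters would cost a factor $M^4$ with this choice of $\nu$, so from now on we replace $r$ by $r+4$ in the definition of $\nu_0$. The properties above are unchanged, and now
\[
 f^{[r+4]}\ll\nu,\qquad
 \int_\cX\big(f^{[r+4]}\big)^{12}\nu^{-5}\,dg\ll\int_\cX\nu^{10}\,dg\ll M^{50}.
\]

Put $V_m=D^{-1}\ell^{1-|m|}X_m$ for $m\ne1$. For $|s|\ll\ell$, \eqref{eq:triangular} shows that $a_s^{-1}V_ma_s$ is, modulo the centre, a bounded combination of the $V_{m'}$, and hence of the $Y^D_{m'}$. Let $\cF_1$ be obtained from $\cF$ by possibly replacing $\Psi$ with $\Psi'$ and then applying at most four of the $V_m$. Then $\cF_1(g)=\int_If_s(ga_s)\,ds$, where $I=[-C\ell,C\ell]$ for a fixed $C$ and $f_s^{[r]}\ll f^{[r+4]}$. Therefore
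\begin{equation}\label{eq:L12}
 \int_\cX|\cF_1|^{12}\cN_I^{-5}\,dg\ll M^{91}D^6\ell .
\end{equation}

Third, we pass from this mean value to the point $g_0$. For $\beta\in[0,1]^5$ put
\[
 q_\beta=\sum_{j=1}^4\beta_jD^{-1}\ell^{1-j}m_j,\qquad h_\beta=\exp X_{q_\beta},\qquad
 g_\beta=g_0h_\beta a_{\beta_5\ell}.
\]
The derivative of $\cF(g_\beta)$ in $\beta_5$ replaces $\Psi$ by $-\Psi'$. Modulo the centre, the commutators of the $V_m$ are bounded combinations of the $V_m$. So the derivatives in $\beta_1,\dots,\beta_4$ act as combinations of the $V_m$ whose coefficients, with all their $\beta$-derivatives, are bounded. As in \eqref{eq:sobolev},
\begin{equation}\label{eq:point}
 |\cF(g_0)|^{12}\ll\sum_{\cF_1}\int_{[0,1]^5}|\cF_1(g_\beta)|^{12}\,d\beta .
\end{equation}
The local constancy of $\nu$ and \eqref{eq:three} also give
\begin{equation}\label{eq:N}
 \cN_I(g_\beta)\ll\int_{|s|\le(C+1)\ell}\nu(g_0a_s)\,ds\ll\cE\ell .
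\end{equation}

The polynomials $1,m_1,\dots,m_4,q_0$ form a basis, with transition matrices to and from the monomials bounded uniformly in $T$, and $q_\beta=o(1)$. As $\cG$ is unimodular, its Haar measure in the coordinates $zg_\beta$, with $z$ central, is
\begin{equation}\label{eq:haar}
 \asymp D^{-4}\ell^{-6}\cdot\ell\,d\beta\,dz .
\end{equation}

We claim that $(z,\beta)\mapsto\Gamma zg_\beta$ is injective for large $T$. Suppose that $\gamma_0zg_\beta=z'g_{\beta'}$ with $\gamma_0\in\Gamma$, and put $\tau=(\beta_5'-\beta_5)\ell$. Modulo the centre,
\[
 \gamma_0=g_0\,h_{\beta'}a_\tau h_\beta^{-1}\,g_0^{-1}.
\]
We have
\[
 \lin(h_\beta)=\begin{pmatrix}1+O(\ell^{-2})&O(\ell^{-3})\\O(\ell^{-1})&1+O(\ell^{-2})\end{pmatrix},\qquad
 \lin(g_0)=\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}\kappa&0\\0&\kappa^{-1}\end{pmatrix},
\]
and $\bar h_\beta(0,0)=(O(\ell^{-3}),O(1))$. Since $Q\ell^{-3}=o(1)$ and $\tau/Q=o(1)$, the integer matrix $\lin(\gamma_0)$ is within $o(1)$ of the identity, and so equals it. Then $\lin(a_\tau)=\lin(h_{\beta'})^{-1}\lin(h_\beta)$, and the lower left entry gives $\tau\ll1/\ell$ by \eqref{eq:flow}. Thus $h_{\beta'}a_\tau h_\beta^{-1}$ acts on the plane as a translation by $(O(1/\ell),O(1))$. Consequently $\bar\gamma_0$ is a translation by a vector of length $O(\kappa/\ell+1/\kappa)=o(1)$, which forces $\gamma_0=1$. Now $\bar h_\beta=\bar h_{\beta'}\bar a_\tau$, with $q_\beta$, $q_{\beta'}$ and $\tau$ all $o(1)$. The inverse function theorem gives $\tau=0$ and $q_\beta=q_{\beta'}$, which proves the claim.

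Combining the claim with \eqref{eq:L12}--\eqref{eq:haar}, we conclude that
\[
 |\cF(g_0)|^{12}\ll D^4\ell^5\cdot(\cE\ell)^5\cdot M^{91}D^6\ell
 =M^{91}D^{10}\ell^{11}\cE^5. \qedhere
\]
\end{proof}

\section{Proof of the mean value theorem}\label{sec:mean}

\begin{proposition}\label{prop:induction}
If $j\ge0$ and $R^{10(j+1)}\le\ell$, then $RM^{4j+1}$ is admissible for $R^j$.
\end{proposition}

\begin{proof}
We use induction on $j$, noting that $j\le1/\delta$. The case $j=0$ follows from Lemmas~\ref{lem:theta} and~\ref{lem:cusp}.

Let $j\ge1$, and put $\Delta=R^{j-1}$ and $\cE=RM^{4j-3}$. Let $A=A_{R\Delta,W}$ be a block. For each integer $|b|\le R$, let $A_b$ be the block of length $\Delta$ with weight $y\mapsto\phi(y)W((y+b)/R)$. By \eqref{eq:shift},
\begin{equation}\label{eq:split}
 A(g_0a_s)=R^{-1/2}\sum_{|b|\le R}A_b(g_0a_{s+b\Delta}).
\end{equation}
The difference $A_b-A_b^\circ$ is supported where $\sigma_\Delta>M$. Lemmas~\ref{lem:moment} and~\ref{lem:cusp} therefore give
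\[
 \int_{|s|\le(C+1)\ell}|(A_b-A_b^\circ)(g_0a_s)|^2\,ds\ll L\ell .
\]
Replacing every $A_b$ by $A_b^\circ$ in \eqref{eq:split} thus causes an error whose square has integral $O(RL\ell)$ over $|s|\le C\ell$. This is acceptable.

Fix a nonnegative $\Psi\in C_c^\infty(\R)$ with $\Psi\ge1$ on $[-C,C]$. It remains to bound
\[
 \frac1R\sum_{|b|,|b'|\le R}\int\Psi(s/\ell)\,A_b^\circ(g_0a_{s+b\Delta})\,\overline{A_{b'}^\circ(g_0a_{s+b'\Delta})}\,ds .
\]
By Cauchy's inequality and the induction hypothesis, the terms with $|b-b'|<M^4$ contribute $O(M^4\cE\ell)$. To each other term we apply Lemma~\ref{lem:correlation} with $D=|b-b'|\Delta\le2R^j$, after translating $s$ and conjugating if necessary. By \eqref{eq:sizes} we have $M^{91}D^{10}/\ell\ll R^{-9}$. These terms therefore contribute
\[
 \ll R\cdot\ell R^{-3/4}\cE^{5/12}\le\cE\ell,
\]
since $\cE\ge R$. Hence $M^4\cE=RM^{4j+1}$ is admissible for $R^j$.
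\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Take the largest $j$ allowed in Proposition~\ref{prop:induction}, and put $\Delta=R^j$. Then
\[
 \ell^{1/10}R^{-2}<\Delta\le\ell^{1/10}R^{-1},\qquad Q/\Delta\ge2T^{3/10},
\]
and $T^{6\delta}$ is admissible for $\Delta$. Put $c_n=n^{-1/2+iT}w(s_n/\ell)$ and
\[
 F(s)=\sum_nc_n\,\phi\Big(\frac{s_n-s}\Delta\Big).
\]
This function is supported in $|s|\le2\ell$, and
\[
 \int F(s)e^{i\tau s/Q}\,ds=\Delta\sum_nc_ne^{i\tau s_n/Q}\int\phi(y)e^{-i\tau\Delta y/Q}\,dy .
\]
For $|\tau|\le Q/\Delta$ the last integral has real part at least $\cos1$. The sum over $n$ has the same modulus as the sum in \eqref{eq:mean} at $t=T+\tau$. By Plancherel's theorem, the left side of \eqref{eq:mean} is $\ll Q\Delta^{-2}\int|F|^2$.

Expand $w(s_n/\ell)$ by Taylor's formula about $s/\ell$. Since $\Delta/\ell\ll T^{-1/6}$, a bounded number of terms suffices, and \eqref{eq:sum} gives
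\[
 F(s)\ll\kappa^{-1}\Delta^{1/2}\sum_{0\le b\le100}\big|A_{\Delta,y^b\phi}(g_0a_s)\big|+T^{-10}.
\]
Hence $\int|F|^2\ll Q^{-1}\Delta T^{6\delta}\ell$. The left side of \eqref{eq:mean} is therefore
\[
 \ll T^{6\delta}\ell/\Delta\ll T^{8\delta}\ell^{9/10}\ll T^{3/10+8\delta}U^{-9/10}.
\]
Taking $\delta\le\eps/8$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We detect sign changes by the method of Hardy and Littlewood, comparing the integral of a function with the integral of its modulus. Derivatives are included for use in the next section.

\begin{proposition}\label{prop:gaps}
Fix an integer $k\ge0$, a number $0<\lambda\le4/27$ and $\eps>0$, and put $U=T^\lambda$. The set of $\tau\in[0,T^{3/10}]$ such that $Z^{(k)}$ does not change sign in $(T+\tau,T+\tau+U)$ has measure
\[
 \ll T^{3/10+\eps}U^{-2k-9/10}.
\]
\end{proposition}

\begin{proof}
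We may assume that $\eps<\lambda$. For $T\le t\le2T$ we have
\[
 \zeta(\tfrac12+it)=\sum_{n\le T}n^{-1/2-it}+O(T^{-1/2}),\qquad \zeta(\tfrac12+it)\ll T^{1/4};
\]
see \cite[Theorem~4.11 and \S5.1]{Titchmarsh}. For $0\le\tau\le2T^{3/10}$, Stirling's formula gives $\vartheta(T+\tau)=\vartheta(T)+\tau\log P+O(T^{-2/5})$. In this range, therefore,
\begin{equation}\label{eq:Z}
 Z(T+\tau)=e^{i\vartheta(T)}\sum_{n\le T}n^{-1/2-iT}(P/n)^{i\tau}+O(T^{-1/10}).
\end{equation}

Fix a nonnegative $K\in C_c^\infty((0,1))$ with $\int K=1$. For $0\le\tau\le T^{3/10}$ and $\xi\in\{0,\log P\}$, put
\[
 \mathcal I(\tau,\xi)=\int Z^{(k)}(T+\tau+Uy)\,e^{-i\xi Uy}K(y)\,dy .
\]
Integrating by parts $k$ times and inserting \eqref{eq:Z}, we get
\begin{equation}\label{eq:I}
 \mathcal I(\tau,\xi)=\frac{e^{i\vartheta(T)}}{(-U)^k}\sum_{n\le T}n^{-1/2-iT}
 \int\Big(\frac Pn\Big)^{i(\tau+Uy)}\frac{d^k}{dy^k}\big(e^{-i\xi Uy}K(y)\big)\,dy+o(1).
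\end{equation}
By repeated integration by parts, the terms with $U|\log(P/n)-\xi|\ge T^{\eps/4}$ contribute $o(1)$ in total.

If $\xi=\log P$, only $n=1$ remains, and this term has modulus $(\log P)^k$. Thus $|\mathcal I(\tau,\log P)|\ge1/2$ for every $\tau$. If $Z^{(k)}$ does not change sign in $(T+\tau,T+\tau+U)$, it follows that
\begin{equation}\label{eq:lower}
 |\mathcal I(\tau,0)|=\int|Z^{(k)}(T+\tau+Uy)|K(y)\,dy\ge|\mathcal I(\tau,\log P)|\ge\tfrac12 .
\end{equation}

Now take $\xi=0$. Let $w$ be as in Theorem~\ref{thm:mean}, with $w=1$ on $[-1/2,1/2]$, and put
\[
 S(t)=\sum_nn^{-1/2-it}\,w\big(UT^{-\eps/2}\log(n/P)\big).
\]
This weight may be inserted in \eqref{eq:I} at a cost of $o(1)$. Hence
\[
 \mathcal I(\tau,0)\ll U^{-k}\int_0^1|S(T+\tau+Uy)|\,dy+o(1).
\]
By Cauchy's inequality, the set of $\tau$ satisfying \eqref{eq:lower} has measure
\[
 \ll U^{-2k}\int_T^{T+2T^{3/10}}|S(t)|^2\,dt .
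\]
Theorem~\ref{thm:mean}, with $\lambda-\eps/2$ and $\eps/2$ in place of $\lambda$ and $\eps$, gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $H=T^\theta$ and $U=T^\lambda$, where
\[
 \lambda=\frac{3-10\theta}9+\frac\eps2 .
\]
Since $1/6<\theta\le3/10$, we may take $\eps$ so small that $0<\lambda\le4/27<\theta$. We have $T^{3/10}U^{-9/10}=HT^{-9\eps/20}$. Apply Proposition~\ref{prop:gaps} with $k=0$ and with $\eps/4$ in place of $\eps$. It shows that $Z$ changes sign in $(T+\tau,T+\tau+U)$ for all $\tau\in[0,H-U]$ outside a set of measure $o(H)$. One sign change accounts for a set of $\tau$ of measure at most $U$. Therefore
\[
 \No(T,H)\ge(1-o(1))\frac HU\ge T^{(19\theta-3)/9-\eps}
\]
for large $T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:derivatives}}\label{sec:derivatives}

\begin{proof}[Proof of Theorem~\ref{thm:derivatives}]
Put $H=T^\theta$ and $U=T^\lambda$, where now
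\[
 \lambda=\frac{3-10\theta}{20k+9}+\frac\eps2 .
\]
The first term is less than $3/29<4/27$. It is less than $\theta$ precisely when $\theta>3/(20k+19)$. We may therefore assume that $0<\lambda<\min(\theta,4/27)$. Since $T^{3/10}U^{-2k-9/10}\le HT^{-\eps}$, Proposition~\ref{prop:gaps} shows that $Z^{(k)}$ changes sign in $(T+\tau,T+\tau+U)$ for all $\tau\in[0,H-U]$ outside a set of measure $o(H)$. Hence it has at least $(1-o(1))H/U$ sign changes in $(T,T+H]$, which proves the theorem.
\end{proof}

\begin{remark}
The two ends of the range in Theorem~\ref{thm:main} have different origins. The exponent $1/6$ comes from the term $\kappa$ in the proof of Lemma~\ref{lem:cusp}, which records the excursion of the orbit into the cusp at $n=P$. The exponent $3/10$ comes from the ratio $D^{10}/\ell$ in Lemma~\ref{lem:correlation}. To reach the exponent $\theta$ in shorter intervals by this route, one would need cancellation in that lemma when $D^{10}$ exceeds $\ell$ by a power of $T$. We have not obtained this.
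\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2608.13637.

\bibitem{Bala} R. Balasubramanian, \emph{An improvement on a theorem of Titchmarsh on the mean square of $|\zeta(\frac12+it)|$}, Proc. London Math. Soc. (3) \textbf{36} (1978), 540--576.

\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.

\bibitem{Bourgain} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. \textbf{30} (2017), 205--224.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

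\bibitem{Conrey} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. \textbf{399} (1989), 1--26.

\bibitem{EM} N. D. Elkies and C. T. McMullen, \emph{Gaps in $\sqrt n$ mod $1$ and ergodic theory}, Duke Math. J. \textbf{123} (2004), 95--139.

\bibitem{Folland} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{Hardy} G. H. Hardy, \emph{Sur les z\'eros de la fonction $\zeta(s)$ de Riemann}, C. R. Acad. Sci. Paris \textbf{158} (1914), 1012--1014.

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Contributions to the theory of the Riemann zeta-function and the theory of the distribution of primes}, Acta Math. \textbf{41} (1918), 119--196.

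\bibitem{Ivic} A. Ivi\'c, \emph{The Riemann Zeta-Function}, Wiley, 1985.

\bibitem{Karatsuba81} A. A. Karatsuba, \emph{On the distance between adjacent zeros of the Riemann zeta function lying on the critical line}, Trudy Mat. Inst. Steklov. \textbf{157} (1981), 49--63.

\bibitem{Karatsuba84} A. A. Karatsuba, \emph{On the zeros of the function $\zeta(s)$ on short intervals of the critical line}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 569--584.

\bibitem{Knausgard} K. M. Knausg\aa rd, \emph{More than 83.9\% of the zeros of the Riemann zeta function are distinct and more than 67.35\% are simple and on the critical line}, arXiv:2610.08965.

\bibitem{Lamzouri} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

\bibitem{Levinson} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. \textbf{13} (1974), 383--436.

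\bibitem{LMWY} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang, \emph{An effective version of the Oppenheim conjecture with a polynomial error rate}, preprint, 2023.

\bibitem{Marklof} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. (2) \textbf{158} (2003), 419--471.

\bibitem{Moser} J. Moser, \emph{On a theorem of Hardy--Littlewood in the theory of the Riemann zeta-function} (in Russian), Acta Arith. \textbf{31} (1976), 45--51.

\bibitem{Selberg} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid. Akad. Oslo I (1942), no.~10, 1--59.

\bibitem{Steuding} J. Steuding, \emph{On simple zeros of the Riemann zeta-function in short intervals on the critical line}, Acta Math. Hungar. \textbf{96} (2002), 259--308.

\bibitem{SD} H. P. F. Swinnerton-Dyer, \emph{The number of lattice points on a convex curve}, J. Number Theory \textbf{6} (1974), 128--135.

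\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\bibitem{Wang} B. Wang, \emph{Simple critical zeros and distinct zeros of the Riemann zeta function in short intervals}, arXiv:2609.07918.

\end{thebibliography}
\end{document}
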